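\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ave}{Ave}
\newcommand{\eps}{\varepsilon}
\newcommand{\orho}{\overline{\rho}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}

\title{The uniform quotients of $\ell_p$ and of $c_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A question of Bates, Johnson, Lindenstrauss, Preiss and Schechtman asks whether the uniform quotients of $\ell_p$ are, up to isomorphism, just its linear quotients. Lima and Randrianarivony proved this for $1<p<2$. We prove it in the remaining case $2<p<\infty$, by showing that asymptotic smoothness estimates pass from a superreflexive space to its uniform and coarse quotients. Superreflexivity cannot be omitted: we also show that every separable Banach space is a uniform quotient of $c_0$, and of Tsirelson's original space.
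\end{abstract}

\section{Introduction}

Let $X$ and $Y$ be real Banach spaces, and write $B(x,r)$ for closed balls. A uniformly continuous map $T:X\to Y$ is a \emph{uniform quotient map} if to each $\eps>0$ there corresponds a $\delta>0$ with
\[
B(Tx,\delta)\subseteq T(B(x,\eps))\qquad (x\in X).
\]
Such a map is onto, and $Y$ is then a \emph{uniform quotient} of $X$. When $T$ is Lipschitz and $\delta$ can be taken proportional to $\eps$, one speaks of a \emph{Lipschitz quotient}. Following Zhang \cite{Z1}, we call $T$ a \emph{coarse quotient map} if $\sup\{\|Tx-Tx'\|:\|x-x'\|\le1\}<\infty$ and there is $K\ge0$ such that to each $r>0$ there corresponds an $R>0$ with $B(Tx,r)\subseteq T(B(x,R))+KB_Y$ for all $x$. Uniform quotient maps between Banach spaces are coarse quotient maps, as one sees by subdividing segments.

Bates, Johnson, Lindenstrauss, Preiss and Schechtman \cite{BJLPS} proved that a uniform quotient of $L_p=L_p[0,1]$, $1<p<\infty$, is isomorphic to a linear quotient of $L_p$, and asked whether the same holds for $\ell_p$. Lima and Randrianarivony \cite{LR} used property $(\beta)$ to show that $\ell_q$ is not a uniform quotient of $\ell_p$ when $1<p<q<\infty$, and deduced a positive answer for $1<p<2$. Their theorem has since been extended to more general spaces and to coarse quotients \cite{DKLR,Z1,BZ,Z2,BG}.

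These results exploit the convexity of the domain, and they do not exclude $\ell_q$ when $2\le q<p$. Neither does \cite{BJLPS}, since in that range $\ell_q$ is a linear quotient of $L_p$. It is shown in \cite{JLPS1} that $\ell_2$ is not a \emph{Lipschitz} quotient of $\ell_p$ for $p>2$, but the proof uses differentiation at small scales. The question for uniform quotients is recorded in the recent monograph \cite{BaLa}.

Here we complete the answer: \emph{for every $1<p<\infty$, a uniform or coarse quotient of $\ell_p$ is isomorphic to a linear quotient of $\ell_p$} (Theorem \ref{lp}). In particular, the theorem of Lima and Randrianarivony holds for all $q\ne p$. The main step is that the modulus of asymptotic uniform smoothness of a superreflexive space passes to its coarse quotients, after renorming and with an arbitrarily small additive error (Theorem \ref{main}). For Lipschitz quotients of Asplund spaces there is no error term (Theorem \ref{lip}). For uniform quotients of general spaces the statement is false, because \emph{every separable Banach space is a uniform quotient of $c_0$} (Theorem \ref{c0}).

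The norms that we use, and the idea of averaging them over many scales, come from the work of Godefroy, Kalton and Lancien \cite{GKL1,GKL2} on Lipschitz and uniform homeomorphisms; see \cite{DL} for coarse equivalences. Those proofs depend on the Gorelik principle, which fails for uniform quotient maps \cite{BJLPS}. Lemma \ref{transfer} takes its place. It requires only that one scalar function $y^*\circ T$ be almost affine on one ball.

Section \ref{smooth} contains the facts about smoothness that we need, and Section \ref{large} those about quotient maps. Section \ref{tree} is independent of these two and prepares the result on $c_0$. The theorems are proved in Section \ref{results}.

\section{Uniform and asymptotic uniform smoothness}\label{smooth}

The modulus of asymptotic uniform smoothness of $X$ (see \cite{JLPS1}) is
\[
\orho_X(t)=\sup_{\|u\|=1}\ \inf_{X_0}\ \sup_{w\in X_0,\ \|w\|\le t}\|u+w\|-1,
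\]
where $X_0$ runs over the closed subspaces of finite codimension. The space is \emph{asymptotically uniformly smooth} if $\orho_X(t)/t\to0$ as $t\to0$. For $0<t\le 1$ we have $\orho_{\ell_p}(t)=(1+t^p)^{1/p}-1\le t^p$ and $\orho_{c_0}(t)=0$. The distance from a weakly null sequence $(w_n)$ to any such $X_0$ tends to $0$. Hence, if $\|w_n\|\le t\|v\|$ for all $n$, then
\begin{equation}\label{weaknull}
\limsup_n\|v+w_n\|\le(1+\orho_X(t))\|v\|.
\end{equation}

The first two lemmas are standard.

\begin{lem}\label{renorm}
Let $X$ be superreflexive and $0<\eps<1$. There is a uniformly smooth norm $\|\cdot\|'$ on $X$ such that $\|\cdot\|'\le\|\cdot\|\le(1+\eps)\|\cdot\|'$ and $\orho_{(X,\|\cdot\|')}(t)\le\orho_X(t)+2\eps$ for $0<t\le1$.
\end{lem}

\begin{proof}
By Enflo's theorem (see \cite[Appendix A]{BL}), $X^*$ has an equivalent uniformly convex norm $\|\cdot\|_0\le\|\cdot\|$. The norm $(\|\cdot\|^2+\eps\|\cdot\|_0^2)^{1/2}$ is also uniformly convex, and we let $\|\cdot\|'$ be its predual norm. If $\|u\|'=1$ and $\|w\|'\le t$, then $\|w/(1+\eps)\|\le t$ and
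\[
\|u+w\|'\le\Big\|\frac{u}{\|u\|}+\frac{w}{1+\eps}\Big\|+2\eps.\qedhere
\]
\end{proof}

We denote a norm and its dual norm by the same symbol.

\begin{lem}\label{duality}
Let $|\cdot|$ be a norm on $Y$ with $|y|\le\|y\|\le A|y|$, and let $a>0$ and $\rho\ge0$. Suppose that $|y^*|+ab\le1+\rho$ whenever a net $(y^*_\alpha)$ with $|y_\alpha^*|\le1$ converges weak$^*$ to $y^*$ and $\|y_\alpha^*-y^*\|\to b$. Then $\orho_{(Y,|\cdot|)}(a/A)\le\rho$.
\end{lem}

\begin{proof}
Otherwise there are $\lambda>1+\rho$ and $y$ with $|y|=1$ such that each closed finite-codimensional subspace $\alpha$ contains a vector $w_\alpha$ with $|w_\alpha|\le a/A$ and $|y+w_\alpha|>\lambda$. Under reverse inclusion, $(w_\alpha)$ is a weakly null net, and $\|w_\alpha\|\le a$. Choose $y_\alpha^*$ with $|y_\alpha^*|=1$ and $y_\alpha^*(y+w_\alpha)>\lambda$. Along a subnet, $y_\alpha^*\to y^*$ weak$^*$ and $\|y_\alpha^*-y^*\|\to b$. Passing to the limit in
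\[
\lambda<y_\alpha^*(y)+y^*(w_\alpha)+(y_\alpha^*-y^*)(w_\alpha)
\]
gives $\lambda\le|y^*|+ab$, a contradiction.
\end{proof}

For $g:X\to\RR$ and $d\ge0$, let $\Lip_d(g)$ be the supremum of $|g(x)-g(x')|/\|x-x'\|$ over all $x\neq x'$ with $\|x-x'\|\ge d$. The next lemma is a version for large distances of the affine approximation argument of \cite{BJLPS}.

\begin{lem}\label{affine}
Let $X$ be uniformly smooth and let $A,\eps>0$. There are $\eta>0$ and $M>1$ with the following property. If $d>0$ and $g:X\to\RR$ satisfies
\[
\Lip_d(g)\le A,\qquad \Lip_d(g)-\Lip_{Md}(g)\le\eta,
\]
then there are $x\in X$, $s\ge2d$ and $x^*\in X^*$ such that $\|x^*\|=\Lip_d(g)$ and
\begin{equation}\label{flat}
|g(x+h)-g(x)-x^*(h)|\le\eps s\qquad\text{whenever }\|h\|\le2s.
\end{equation}
\end{lem}

\begin{proof}
By uniform smoothness there is $0<\delta<1/4$ such that
\[
\|u+v\|\le1+u^*(v)+\frac{\eps\delta}{4A}
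\]
whenever $\|u\|=1$, $u^*$ is the norming functional of $u$, and $\|v\|\le2\delta$. Put $\eta=\eps\delta/8$ and $M=4/\delta$.

Write $a=\Lip_d(g)$. There are points $x\pm ru$, with $\|u\|=1$ and $2r\ge Md$, such that
\[
g(x+ru)-g(x-ru)\ge2r(a-2\eta).
\]
Let $s=\delta r\ge2d$. If $\|h\|\le2s$, then
\[
d\le r/2\le\|ru\pm h\|\le r\pm u^*(h)+\frac{\eps s}{4A}.
\]
Comparing $g(x+h)$ with $g(x+ru)$ and with $g(x-ru)$, we obtain
\[
g(x+ru)-ar-\frac{\eps s}4\le g(x+h)-au^*(h)\le g(x-ru)+ar+\frac{\eps s}4.
\]
The two bounds do not depend on $h$, and they differ by at most $4\eta r+\eps s/2=\eps s$. They apply in particular to $h=0$, so \eqref{flat} holds with $x^*=au^*$.
\end{proof}

\section{Quotient maps at large distances}\label{large}

We use the Lipschitz and co-Lipschitz principles for large distances \cite{BL,Z1} in the following form.

\begin{lem}\label{normal}
Let $T:X\to Y$ be a coarse quotient map. After $T$ is multiplied by a suitable positive number, there are $L\ge1$ and $K\ge0$ such that
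\begin{enumerate}
\item[(a)] $\|Tx-Tx'\|\le L\|x-x'\|+K$ for all $x,x'\in X$;
\item[(b)] for all $x\in X$ and $y\in Y$ there is $h\in X$ with $\|h\|\le\|y\|$ and $\|T(x+h)-Tx-y\|\le K$.
\end{enumerate}
For a Lipschitz quotient map one can take $K=0$.
\end{lem}

\begin{proof}
Every multiple of $T$ satisfies an inequality of the form (a), as we see by cutting $[x,x']$ into pieces of length at most $1$. For (b), choose $r,R>0$ such that $B(Tx,2r)\subseteq T(B(x,R))+rB_Y$ for all $x$. Let $y\neq0$ and $n=\lfloor\|y\|/r\rfloor$. Starting from $x_0=x$, we find $x_i\in B(x_{i-1},R)$, $1\le i\le n$, with $Tx_i$ within $r$ of $Tx+iry/\|y\|$. Then $\|x_n-x\|\le(R/r)\|y\|$ and $\|Tx_n-Tx-y\|\le2r$. So $(R/r)T$ satisfies (b). The last assertion follows from the definition.
\end{proof}

For the rest of this section $Y\ne\{0\}$ and $T$ satisfies (a) and (b). For $y^*\in Y^*$ and $d>0$ put
\[
|y^*|_d=\Lip_d(y^*\circ T).
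\]
This is nonincreasing in $d$. As a function of $y^*$, it is a supremum of weak$^*$ continuous seminorms, and so it is weak$^*$ lower semicontinuous. Moreover
\begin{equation}\label{equiv}
\|y^*\|\le|y^*|_d\le(L+K/d)\|y^*\|.
\end{equation}
The upper bound follows from (a). For the lower bound, let $\|y\|=1$ and use (b) to find $h$ with $\|h\|\le r$ and $\|Th-T0-ry\|\le K$. For large $r$, (a) forces $\|h\|\ge d$, whence $|y^*|_d\ge|y^*(y)|-K\|y^*\|/r$. Now let $r\to\infty$. Thus $|\cdot|_d$ is the dual of an equivalent norm on $Y$.

The next lemma is the key step. Lifts of vectors of $Y$ need not lie near a given finite-codimensional subspace of $X$, but many of them lie near a common translate of it. On a ball where $y^*\circ T$ is almost affine, this translation does no harm.

\begin{lem}\label{transfer}
Let $y^*\in Y^*$, and suppose that $g=y^*\circ T$ satisfies \eqref{flat} for some $x\in X$, $x^*\in X^*$ and $s,\eps>0$. If a net $(y_\alpha^*)$ converges weak$^*$ to $y^*$ and $\|y_\alpha^*-y^*\|\to b$, then for $0<t\le1$,
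\[
(1+\orho_X(t))\liminf_\alpha|y_\alpha^*|_{s/2}\ \ge\ \|x^*\|+\frac{bt}4-2\eps-\frac{Kb}s.
\]
\end{lem}

\begin{proof}
Passing to a subnet, we may assume that the lower limit is a limit. Put $z_\alpha^*=y_\alpha^*-y^*$ and fix $0<\kappa<t/2$. Choose a unit vector $u$ with $x^*(u)\ge\|x^*\|-\kappa$. Then choose a closed finite-codimensional subspace $X_0\subseteq\ker x^*$ such that
\[
\|u+w\|\le1+\orho_X(t)+\kappa\qquad(w\in X_0,\ \|w\|\le t).
\]
Pick $y_\alpha\in B_Y$ with $z_\alpha^*(y_\alpha)\ge\|z_\alpha^*\|-\kappa$. By (b) there are $h_\alpha\in X$ with
\[
\|h_\alpha\|\le\frac t4,\qquad\Big\|T(x+sh_\alpha)-Tx-\frac{st}4y_\alpha\Big\|\le K.
\]
Since $X/X_0$ is finite-dimensional, we may pass to a subnet on which the images of the $h_\alpha$ in $X/X_0$ are at mutual distances less than $\kappa$. Let $h$ be one fixed term of this subnet. Each $h_\alpha-h$ is within $\kappa$ of a vector of $X_0$, and that vector has norm at most $t/2+\kappa\le t$.

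Set $x_\alpha=x+sh_\alpha$ and $x'=x+s(h-u)$. Both points lie in $B(x,2s)$, and $x_\alpha-x'=s(u+h_\alpha-h)$. Therefore
\begin{equation}\label{dist}
\frac s2\le\|x_\alpha-x'\|\le s(1+\orho_X(t)+2\kappa).
\end{equation}
By \eqref{flat},
\[
y^*(Tx_\alpha-Tx')\ge s\,x^*(u+h_\alpha-h)-2\eps s\ge s\big(\|x^*\|-\kappa-\kappa\|x^*\|-2\eps\big).
\]
By the choice of $h_\alpha$,
\[
z_\alpha^*(Tx_\alpha-Tx')\ge z_\alpha^*(Tx-Tx')+\frac{st}4(\|z_\alpha^*\|-\kappa)-K\|z_\alpha^*\|.
\]
Here $z_\alpha^*(Tx-Tx')\to0$, because $x'$ does not depend on $\alpha$. By \eqref{dist}, the sum of the two left-hand sides is at most $s(1+\orho_X(t)+2\kappa)|y_\alpha^*|_{s/2}$. Divide by $s$, take the limit in $\alpha$, and let $\kappa\to0$.
\end{proof}

\section{Maps into the countably branching tree}\label{tree}

Let $\TT$ be the metric tree whose vertices are the finite sequences of positive integers, each joined to its one-term extensions by edges isometric to $[0,1]$. Its root is the empty sequence. As a complete $\RR$-tree, $\TT$ is hyperconvex \cite{Ki}. Equivalently, every $1$-Lipschitz map from a subset of a metric space into $\TT$ has a $1$-Lipschitz extension to the whole space (see \cite[Chapter 1]{BL}).

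The idea of building quotient maps through a tree, by successive extensions, is due to Johnson, Lindenstrauss, Preiss and Schechtman \cite{JLPS2}, who applied it to spaces containing $\ell_1$. In $c_0$ we need other ways to increase the distances between the points at which new values are prescribed. Lemmas \ref{colours} and \ref{labels} provide them.

\begin{lem}\label{extend}
Let $Z$ be a metric space, $A\subseteq Z$ and $r>0$. Let $F:Z\to\TT$ and $G:A\to\TT$ be $1$-Lipschitz, with $d(Ga,Fa)\le r$ for $a\in A$. Then $G$ has a $1$-Lipschitz extension to $Z$ that is everywhere within $r$ of $F$.
\end{lem}

\begin{proof}
Give $Z\times\{0,r\}$ the sum metric. The map equal to $F$ on $Z\times\{0\}$ and to $G$ on $A\times\{r\}$ is $1$-Lipschitz. Extend it, and restrict the extension to $Z\times\{r\}$.
\end{proof}

Functions on a finite set carry the supremum norm, and their means refer to the uniform probability.

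\begin{lem}\label{colours}
For every finite set $\Gamma$ there are a finite set $D$ and sets $H_\gamma$, $\gamma\in\Gamma$, of mean-zero functions on $D$ such that
\begin{enumerate}
\item[(i)] for each $\gamma$, every mean-zero function on $D$ is within $320$ of a member of $H_\gamma$;
\item[(ii)] if $u\in H_\gamma$, $u'\in H_{\gamma'}$ and $\gamma\ne\gamma'$, then $\max(u-u')\ge40$ and $\min(u-u')\le-40$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D=\{-1,1\}^\Gamma$, with coordinate functions $r_\gamma$. Let $H_\gamma$ consist of the functions $80r_\gamma+320v$, where $v$ is integer-valued with mean zero. The values of any mean-zero function can be rounded, each up or down, to integers with sum zero. This gives (i). In (ii), $|u-u'|\ge160$ on the half of $D$ where $r_\gamma\ne r_{\gamma'}$. As $u-u'$ has mean zero, its positive and negative parts both have mean at least $40$.
\end{proof}

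Let $(e_n)$ be the unit vector basis of $c_0$, and let $\Sigma=\{\lambda e_n:\lambda\ge0,\ n\in\NN\}\subseteq c_0$. For $\xi=\lambda e_n\in\Sigma$ put $\lfloor\xi\rfloor=\lfloor\lambda\rfloor e_n$. Put $\xi^+=(\lambda+40)e_n$ if $\lambda>0$, and $0^+=0$. The map $\xi\mapsto\xi^+$ does not decrease distances, as one checks coordinatewise.

\begin{lem}\label{labels}
There are maps $S_t:c_0\to\Sigma$, $t\ge40$, with $\|S_tw-S_{t'}w'\|\le|t-t'|+\|w-w'\|$, such that the following holds for every $w\in c_0$.
\begin{enumerate}
\item[(i)] For each $t\geq 40$ there is $w'$ with $\|S_{t+40}w'-\lfloor S_tw\rfloor^+\|\le1$.
\item[(ii)] For each sufficiently large $n$ there is $w'$ with $\|S_{40}w'-40e_n\|\le1$.
\end{enumerate}
In both cases $w'$ differs from $w$ in at most one coordinate, and $\|w'-w\|\le81$.
\end{lem}

\begin{proof}
Define
\[
(S_tw)(n)=\max\Big\{0,\ \min\Big\{|w(n)|-t,\ \ t-\sup_{m>n}|w(m)|\Big\}\Big\}.
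\]
This can be nonzero only if $n$ is the last index with $|w(n)|>t$. So $S_tw\in\Sigma$, and the Lipschitz estimate holds in each coordinate.

(i) If $S_tw=\lambda e_n$ with $\lambda\ge1$, increase $|w(n)|$ by $80$. Then $S_{t+40}w'=(\lambda+40)e_n$. If $\|S_tw\|<1$, we arrange that $S_{t+40}w'=0$. When $\|w\|\le t-1$, take $w'=w$. Otherwise let $n$ be the last index with $|w(n)|>t-1$. The second term of the minimum is then at least $1$, so $|w(n)|<t+1$. It suffices to raise $|w(n)|$ to exactly $t+40$.

(ii) If $\sup_{m\ge n}|w(m)|\le1$, replace $w(n)$ by $80$. Then $S_{40}w'=\lambda e_n$ with $39\le\lambda\le40$.
\end{proof}

\begin{prop}\label{horizon}
Let $Y$ be a separable Banach space and $N\in\NN$. There are an integer $m_N$ and $2$-Lipschitz maps $g_0=0,g_1,\dots,g_N:c_0\to Y$ such that for $0\le k<N$ and $x\in c_0$,
\begin{enumerate}
\item[(i)] $\|g_{k+1}(x)-g_k(x)\|\le100$;
\item[(ii)] if $y\in Y$ and $\|y\|\le16$, there is $x'\in B(x,321)$, differing from $x$ in at most $m_N$ coordinates, with $\|g_{k+1}(x')-g_k(x)-y\|\le4$.
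\end{enumerate}
\end{prop}

\begin{proof}
Let $(y_n)$ be a sequence in $B_Y$ all of whose tails are dense in $B_Y$. Define $Q:\TT\to Y$ by $Q(n_1,\dots,n_j)=y_{n_1}+\dots+y_{n_j}$ on vertices, and affinely on edges. It is $1$-Lipschitz and vanishes at the root. For $\tau\in\TT$, let $\sigma_n\tau$ be obtained by choosing a vertex nearest to $\tau$ and appending $n$ to it sixteen times. Then
\begin{equation}\label{sigma}
d(\sigma_n\tau,\tau)\le20,\qquad\|Q\sigma_n\tau-Q\tau-16y_n\|\le\tfrac12.
\end{equation}

\emph{Step 1: maps into $\TT$.} We construct finite sets $\Omega_k$, where $\Omega_0$ is a point and $\Omega_{k+1}=\Omega_k\times D_k$. We regard $E_k=\ell_\infty(\Omega_k)$ as a subspace of $E_l$ for $l\ge k$, and write $\EE_k:E_l\to E_k$ for averaging over the extra variables. Let $Z_k=E_k\times\Sigma^k$, with the metric
\[
d\big((\varphi,\xi),(\varphi',\xi')\big)=\|\varphi-\varphi'\|+\max_{j\le k}\|\xi_j-\xi_j'\|,
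\]
the maximum being $0$ if $k=0$. The map $\pi:Z_{k+1}\to Z_k$ given by $\pi(\varphi,\xi)=(\EE_k\varphi,\xi_1,\dots,\xi_k)$ is $1$-Lipschitz. Along with the $\Omega_k$ we construct $1$-Lipschitz maps $F_k:Z_k\to\TT$ with bounded range. Let $F_0$ be constantly equal to the root.

Suppose that $\Omega_k$ and $F_k$ are given, and fix an integer $P\ge\diam F_k(Z_k)+40$. Call $z=(\varphi,\xi)\in Z_k$ a \emph{grid point} if the vector
\[
\nu(z)=\big((\varphi(\omega))_{\omega\in\Omega_k},\ \|\xi_1\|,\dots,\|\xi_k\|\big)
\]
has integer entries. Its \emph{colour} $\gamma(z)$ is the residue of $\nu(z)$ modulo $P$. Apply Lemma \ref{colours} to the finite set of colours to obtain $D_k$ and the sets $H_\gamma$. For a grid point $z=(\varphi,\xi)$ and $n\in\NN$, define a subset of $Z_{k+1}$ by
\[
A(z,n)=\big\{(\varphi+u,\xi_1^+,\dots,\xi_k^+,40e_n):\ u(\omega,\cdot)\in H_{\gamma(z)}\text{ for all }\omega\in\Omega_k\big\}.
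\]
We claim that if $(z,n)\ne(z',n')$, $a\in A(z,n)$ and $a'\in A(z',n')$, then
\begin{equation}\label{gain}
d(a,a')\ge\min\{d(z,z')+40,\ P\}.
\end{equation}

Use primes for the components of $z'$ and $a'$. We always have
\[
\|(\varphi+u)-(\varphi'+u')\|\ge\|\varphi-\varphi'\|,\qquad\|\xi_j^+-(\xi_j')^+\|\ge\|\xi_j-\xi_j'\|,
\]
the first because $\EE_ku=\EE_ku'=0$. There are three cases.
\begin{itemize}
\item If the colours differ, apply Lemma \ref{colours}(ii) at a point $\omega$ where $|\varphi-\varphi'|$ is largest. This improves the first inequality by $40$.
\item If the colours agree but $\nu(z)\ne\nu(z')$, then $d(a,a')\ge d(z,z')\ge P$.
\item Suppose that $\nu(z)=\nu(z')$. Whenever $\xi_j\ne\xi_j'$, these are equal positive multiples of different unit vectors, and the second inequality improves by $40$. If there is no such $j$, then $z=z'$ and $n\ne n'$, so $d(a,a')\ge\|40e_n-40e_{n'}\|=40$.
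\end{itemize}
This proves \eqref{gain}. In particular the sets $A(z,n)$ are disjoint.

On their union define $Ga=\sigma_nF_kz$ for $a\in A(z,n)$. By \eqref{sigma},
\[
d(Ga,Ga')\le d(F_kz,F_kz')+40\le\min\{d(z,z')+40,\ P\},
\]
so $G$ is $1$-Lipschitz. Since $d(\pi a,z)\le40$, we also have $d(Ga,F_k\pi a)\le60$. By Lemma \ref{extend}, $G$ extends to a $1$-Lipschitz map $F_{k+1}$ on $Z_{k+1}$ that is within $60$ of $F_k\circ\pi$. Its range is bounded, so the induction continues.

\emph{Step 2: maps on $c_0$.} By relabelling coordinates, identify $c_0$ with $E_N\times(c_0)^N$ under the maximum norm. For $x=(\psi,w_1,\dots,w_N)$ and $0\le k\le N$ put
\[
\theta_kx=\big(\EE_k\psi,\ S_{40k}w_1,\ S_{40(k-1)}w_2,\ \dots,\ S_{40}w_k\big)\in Z_k,\qquad g_k=Q\circ F_k\circ\theta_k.
\]
These maps are $2$-Lipschitz, and $g_0=0$. Since $d(\pi\theta_{k+1}x,\theta_kx)\le40$ and $F_{k+1}$ is within $60$ of $F_k\circ\pi$, we have (i).

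For (ii), let $z=(\varphi,\xi)$ be the grid point obtained by rounding down every coordinate of $\theta_kx$. Then $d(z,\theta_kx)\le2$. By Lemma \ref{colours}(i) there is $u\in E_{k+1}$ within $320$ of $\EE_{k+1}\psi-\EE_k\psi$ such that $u(\omega,\cdot)\in H_{\gamma(z)}$ for all $\omega$. Put
\[
\psi'=\psi-\EE_{k+1}\psi+\varphi+u.
\]
Then $\|\psi'-\psi\|\le321$ and $\EE_{k+1}\psi'=\varphi+u$. Modify $w_j$, $j\le k$, by Lemma \ref{labels}(i) with $t=40(k+1-j)$. Modify $w_{k+1}$ by Lemma \ref{labels}(ii), using a large $n$ for which $\|16y_n-y\|\le1/2$. Leave the other $w_j$ unchanged.

The resulting point $x'\in B(x,321)$ differs from $x$ in at most $m_N=|\Omega_N|+N$ coordinates, and $\theta_{k+1}x'$ is within $1$ of a point of $A(z,n)$. Hence $g_{k+1}(x')$ is within $1$ of $Q\sigma_nF_kz$. By \eqref{sigma} the latter is within $1$ of $QF_kz+y$, which is within $2$ of $g_k(x)+y$.
\end{proof}

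\section{Main results}\label{results}

\begin{thm}\label{main}
Let $Y\ne\{0\}$ be a uniform or coarse quotient of a superreflexive space $X$. There is $L\ge1$ such that, for every $\eps>0$, $Y$ has a norm $|\cdot|$ with $|y|\le\|y\|\le2L|y|$ and
\[
\orho_{(Y,|\cdot|)}\Big(\frac t{8L}\Big)\le\orho_X(t)+\eps\qquad(0<t\le1).
\]
\end{thm}

For uniform homeomorphisms, an estimate of this form is proved in \cite{GKL2} without superreflexivity.

\begin{proof}
Let $T$, $L$ and $K$ be as in Lemma \ref{normal}. We take $0<\eps\le1/2$ and prove the estimate with error $6\eps$. Let $X'$ be $X$ with the uniformly smooth norm of Lemma \ref{renorm}. As a map on $X'$, $T$ still satisfies (b), and it satisfies (a) with $3L/2$ in place of $L$. We compute the norms $|\cdot|_d$ with respect to $X'$.

Take $\eta$ and $M$ from Lemma \ref{affine} for $X'$, $A=2L$ and $\eps$. Fix an integer $N\ge2L/(\eta\eps)$, and set
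\[
d_j=M^j(1+K/\eps),\qquad|y^*|=\frac1N\sum_{j=0}^{N-1}|y^*|_{d_j}.
\]
By \eqref{equiv}, $\|y^*\|\le|y^*|_{d_j}\le2L\|y^*\|$. Being weak$^*$ lower semicontinuous, $|\cdot|$ is therefore dual to a norm on $Y$ with $|y|\le\|y\|\le2L|y|$.

Let $0<t\le1$. Suppose that $|y_\alpha^*|\le1$, $y_\alpha^*\to y^*$ weak$^*$, and $\|y_\alpha^*-y^*\|\to b$. Then $\|y^*\|\le1$ and $b\le2$. The numbers $a_j=|y^*|_{d_j}$ form a nonincreasing sequence in $[0,2L]$. So $a_j-a_{j+1}\le\eta$ for all but at most $2L/\eta\le\eps N$ indices $j$.

If $a_j-a_{j+1}\le\eta$, Lemma \ref{affine} shows that $y^*\circ T$ satisfies \eqref{flat} with $\|x^*\|=a_j$ and $s\ge2d_j$. Since $|\cdot|_{d_j}\ge|\cdot|_{s/2}$ and $Kb/s\le\eps$, Lemma \ref{transfer} gives
\[
(1+\orho_{X'}(t))\liminf_\alpha|y_\alpha^*|_{d_j}\ge a_j+\frac{bt}4-3\eps.
\]
For the remaining indices, lower semicontinuity shows that the left-hand side is at least $a_j$, and hence at least $a_j+bt/4-1$. Averaging over $j$ and using $|y_\alpha^*|\le1$, we get
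\[
1+\orho_{X'}(t)\ge|y^*|+\frac{bt}4-4\eps.
\]
Lemma \ref{duality}, with $a=t/4$ and $A=2L$, now yields
\[
\orho_{(Y,|\cdot|)}\Big(\frac t{8L}\Big)\le\orho_{X'}(t)+4\eps\le\orho_X(t)+6\eps.\qedhere
\]
\end{proof}

Because $L$ does not depend on $\eps$, the additive error causes no loss in the exponent below.

\begin{cor}\label{sums}
Let $1<p<\infty$, and let $X$ be superreflexive with $\orho_X(t)\le ct^p$ for $0<t\le1$. If $Y$ is a uniform or coarse quotient of $X$, there is $C$ such that every weakly null sequence $(y_n)$ in $B_Y$ has, for every $k$, terms $y_{n_1},\dots,y_{n_k}$, $n_1<\dots<n_k$, with
\[
\|y_{n_1}+\dots+y_{n_k}\|\le Ck^{1/p}.
\]
In particular, $\ell_q$ is not a uniform or coarse quotient of $\ell_p$ for $1<q<p<\infty$.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} with $\eps=1/k$, and put $\tau=k^{-1/p}/(8L)$. Then $\orho_{(Y,|\cdot|)}(\tau)\le(c+1)/k$. If $|v|\ge1/\tau$, then \eqref{weaknull} gives $|v+y_n|\le(1+(c+2)/k)|v|$ for all large $n$. If $|v|<1/\tau$, then $|v+y_n|\le2/\tau$ for all $n$. Choosing the indices one at a time, we obtain $|y_{n_1}+\dots+y_{n_k}|\le2e^{c+2}/\tau$. So $C=32L^2e^{c+2}$ works. For the last assertion, consider the unit vector basis of $\ell_q$.
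\end{proof}

For Lipschitz quotients, differentiability can replace Lemma \ref{affine}.

\begin{thm}\label{lip}
If $Y\neq\{0\}$ is a Lipschitz quotient of an Asplund space $X$, there are $L\ge1$ and an equivalent norm $|\cdot|$ on $Y$ with $\orho_{(Y,|\cdot|)}(t/(4L))\le\orho_X(t)$ for $0<t\le1$.
\end{thm}

Asymptotically uniformly smooth spaces are Asplund \cite{JLPS1}, so all their Lipschitz quotients can be renormed to be asymptotically uniformly smooth. For Lipschitz homeomorphisms this is in \cite{GKL2}.

\begin{proof}
Take $T$ and $L$ as in Lemma \ref{normal}, with $K=0$, and put $|y^*|=\Lip_0(y^*\circ T)$. This is a dual norm with $\|y^*\|\le|y^*|_d\le|y^*|\le L\|y^*\|$ for all $d>0$. By Preiss's theorem and its mean value estimate \cite{P}, the Lipschitz constant of a real Lipschitz function on an Asplund space is the supremum of the norms of its Fr\'echet derivatives at the points where they exist. Thus, for every $y^*$ and $\eps>0$, the function $y^*\circ T$ satisfies \eqref{flat} for some $x$, $s$ and $x^*$ with $\|x^*\|\ge|y^*|-\eps$. Lemma \ref{transfer}, with $\eps\to0$, then verifies the hypothesis of Lemma \ref{duality} for $a=t/4$, $A=L$ and $\rho=\orho_X(t)$.
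\end{proof}

In contrast, the uniform quotients of $c_0$ are subject to no restriction other than separability.

\begin{thm}\label{c0}
Every separable Banach space $Y$ is a uniform quotient of $c_0$. More generally, let $X$ have a normalized basis $(v_n)$ such that, for some $C$ and all scalars $a_n$,
\begin{equation}\label{schreier}
\Big\|\sum_{n\in F}a_nv_n\Big\|\le C\max_{n\in F}|a_n|\qquad\text{whenever }|F|\le\min F.
\end{equation}
Then there is a uniform quotient map from $X$ onto $Y$ that is also Lipschitz.
\end{thm}

Tsirelson's original space \cite{T} satisfies \eqref{schreier}. It is reflexive, and it has an equivalent norm with $\orho(t)\le ct^p$ for some $p>1$ \cite{KOS}. Taking $Y=\ell_q$ with $1<q<p$, we see that superreflexivity cannot be weakened to reflexivity in Theorem \ref{main} or Corollary \ref{sums}.

\begin{proof}
\emph{Step 1: joining the maps of Proposition \ref{horizon}.} We pass slowly from one value of $N$ to the next, in the spirit of Ribe's construction \cite{R}. Write $g^N_k$ for the maps of the proposition, and define $g_t^N$ for real $t\in[0,N]$ by linear interpolation. Then $g_t^N(x)$ is $2$-Lipschitz in $x$ and $100$-Lipschitz in $t$, and $\|g_t^N(x)\|\le100t$. For $t\ge0$ put
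\[
\lambda_N(t)=\frac1{200}\int_{[1+t,\ e^{200}(1+t)]\,\cap\,(N-1,N]}\frac{dr}r.
\]
These weights sum to $1$, and $\lambda_N(t)\ne0$ only if $1+t<N<e^{200}(1+t)+1$. For $t\le t'$,
\[
\sum_N|\lambda_N(t')-\lambda_N(t)|\le\frac2{200}\log\frac{1+t'}{1+t}\le\frac{t'-t}{100(1+t)}.
\]
For a sequence $\mathbf x=(x_N)$ in $c_0$, let $\Phi(t,\mathbf x)=\sum_N\lambda_N(t)g_t^N(x_N)$. The last estimate and $\|g_t^N(x_N)\|\le100t$ give, for $t\le t'$,
\begin{equation}\label{slow}
\Big\|\Phi(t',\mathbf x')-\Phi(t,\mathbf x)-\sum_N\lambda_N(t')\big(g^N_{t'}(x_N')-g^N_t(x_N)\big)\Big\|\le t'-t.
\end{equation}
In particular, $\|\Phi(t',\mathbf x')-\Phi(t,\mathbf x)\|\le101|t'-t|+2\sup_N\|x_N'-x_N\|$.

Given $(t,\mathbf x)$ and $y\in Y$ with $\|y\|\le1600$, put $t'=\lceil t\rceil+100$. For each $N$ with $\lambda_N(t')\ne0$, apply Proposition \ref{horizon}(ii) to the vector $y/100$, successively for $k=\lceil t\rceil,\dots,t'-1$. We obtain $x_N'\in B(x_N,32100)$, differing from $x_N$ in at most $100m_N$ coordinates, with
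\[
\|g^N_{t'}(x_N')-g^N_t(x_N)-y\|\le400+100.
\]
For all other $N$ let $x_N'=x_N$. By \eqref{slow},
\begin{equation}\label{halve}
\|\Phi(t',\mathbf x')-\Phi(t,\mathbf x)-y\|\le601\le800.
\end{equation}

\emph{Step 2: passing to $X$.} Let $(v_n^*)$ be the coordinate functionals. They are uniformly bounded, and $v_n^*(x)\to0$ for each $x$. Given an infinite set $I\subseteq\NN$, choose $n_0\in I$ and disjoint infinite sets $I_N\subseteq I\setminus\{n_0\}$ with
\[
\min I_N\ge100\sum_{N'\le e^{200}N+1}m_{N'}.
\]
Define $f_I(x)=\Phi(t,\mathbf x)$, where $t=|v_{n_0}^*(x)|$ and $x_N=(v_n^*(x))_{n\in I_N}\in c_0$. The map $f_I:X\to Y$ vanishes at $0$, depends only on the coordinates in $I$, and is Lipschitz with a constant independent of $I$.

The passage from $(t,\mathbf x)$ to $(t',\mathbf x')$ changes the coordinate $n_0$ by at most $101$. The other coordinates that change form a set $F$ with $|F|\le\min F$, or the empty set. Indeed, any two indices $N,N'$ with nonzero weight at $t'$ satisfy $N'\le e^{200}N+1$. Put $R=101+32100C$. By \eqref{schreier} and \eqref{halve}, for all $x\in X$ and $\|y\|\le1600$ there is $h$ supported in $I$ with
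\begin{equation}\label{onestep}
\|h\|\le R,\qquad\|f_I(x+h)-f_I(x)-y\|\le800.
\end{equation}

\emph{Step 3: small distances.} Take disjoint infinite sets $J_0,J_1,\ldots\subseteq\NN$ and define
\[
T_ix=2^{-i}f_{J_i}(2^{i/2}x),\qquad T=\sum_{i\ge0}T_i.
\]
The maps $T_i$ vanish at $0$ and have summable Lipschitz constants, so $T$ is well defined and Lipschitz.

Let $x\in X$, $j\ge0$ and $\|y\|\le1600\cdot2^{-j}$. Start with $y^{(j)}=y$. By \eqref{onestep}, we can choose successively for $i\ge j$ vectors $h_i$ supported in $J_i$, with $\|h_i\|\le2^{-i/2}R$, such that
\[
y^{(i+1)}=y^{(i)}-\big(T_i(x+h_i)-T_ix\big)
\]
has norm at most $1600\cdot2^{-i-1}$. The vector $h=\sum_{i\ge j}h_i$ has norm at most $4R\,2^{-j/2}$. Since $T_i$ depends only on the coordinates in $J_i$, we have $T(x+h)=Tx+y$. Thus
\[
B(Tx,1600\cdot2^{-j})\subseteq T\big(B(x,4R\,2^{-j/2})\big)
\]
for all $x$ and $j$, and $T$ is a uniform quotient map.
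\end{proof}

We finish with the answer to the question of \cite{BJLPS}.

\begin{thm}\label{lp}
Let $1<p<\infty$. For a Banach space $Y$ the following are equivalent:
\begin{enumerate}
\item[(i)] $Y$ is isomorphic to a linear quotient of $\ell_p$;
\item[(ii)] $Y$ is a uniform quotient of $\ell_p$;
\item[(iii)] $Y$ is a coarse quotient of $\ell_p$.
\end{enumerate}
In particular, $\ell_q$ is a uniform or coarse quotient of $\ell_p$ only when $q=p$.
\end{thm}

For $p\le2$ this is contained in \cite{BJLPS,LR,Z1}. For $p>2$ we use two published results. First, a coarse quotient of $L_p$ is isomorphic to a linear quotient of $L_p$ (\cite{Z1}, extending \cite{BJLPS}). The second is a theorem of Johnson \cite{J}; see also \cite[Section 1]{HOS}. It states that a subspace of $L_r$, $1<r<2$, embeds isomorphically into $\ell_r$ if there is $K$ such that each of its normalized weakly null sequences has a subsequence $K$-equivalent to the unit vector basis of $\ell_r$.

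\begin{proof}
Only (iii)$\Rightarrow$(i) for $p>2$ and $Y$ infinite-dimensional needs proof. Let $1/p+1/r=1$. Since $\ell_p$ is a linear quotient of $L_p$, the first result shows that $Y$ is isomorphic to a linear quotient of $L_p$. So $Y$ is reflexive, and after renorming we may assume that $Y^*\subseteq L_r$. It suffices to verify Johnson's condition for $Y^*$, because the adjoint of an embedding of $Y^*$ into $\ell_r$ maps $\ell_p$ onto $Y$. Let $C$ be the constant of Corollary \ref{sums}.

Let $(f_n)$ be a normalized weakly null sequence in $Y^*$. We pass to a subsequence with two standard properties (see \cite[Chapters 5 and 6]{AK}). Since the Haar basis is unconditional, we may assume that $(f_n)$ is $\lambda$-unconditional, where $\lambda$ depends only on $r$. By the subsequence splitting lemma, we may assume that there are disjoint sets $A_n$ such that the functions $|f_n|^r1_{[0,1]\setminus A_n}$ are uniformly integrable and $\theta=\lim_n\|f_n1_{A_n}\|_r$ exists. We claim that
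\begin{equation}\label{theta}
\theta\ge\frac1{4C\lambda}.
\end{equation}

Choose $u_n\in B_Y$ with $f_n(u_n)=1$. We may assume that $u_n\to u$ weakly. Then $y_n=(u_n-u)/2$ is weakly null in $B_Y$, and $f_n(y_n)\to1/2$. As both sequences are weakly null, a further subsequence satisfies $f_n(y_n)\ge1/3$ and $\sum_n\sum_{m\ne n}|f_m(y_n)|\le1/12$. For each $k$, Corollary \ref{sums} provides indices $n_1<\dots<n_k$, with $n_1$ as large as we wish, such that
\[
\frac k4\le\Big(\sum_{i=1}^kf_{n_i}\Big)\Big(\sum_{i=1}^ky_{n_i}\Big)\le Ck^{1/p}\Big\|\sum_{i=1}^kf_{n_i}\Big\|_r.
\]
On the other hand, fix $\eps>0$. By uniform integrability there is $M$ such that, for all large $n$, we can write $f_n=f_n'+f_n''$ with $|f_n'|\le M$ and $\|f_n''\|_r\le\theta+\eps$. Since $r<2$, we have $\Ave_\pm|\sum\pm a_i|^r\le(\sum a_i^2)^{r/2}\le\sum|a_i|^r$ for all scalars $a_i$. Applying this pointwise gives
\[
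\Big\|\sum_{i=1}^kf_{n_i}\Big\|_r\le\lambda\Ave_\pm\Big\|\sum_{i=1}^k\pm f_{n_i}\Big\|_r\le\lambda\big(Mk^{1/2}+(\theta+\eps)k^{1/r}\big).
\]
Combine the two estimates, and let $k\to\infty$ and then $\eps\to0$. This proves \eqref{theta}.

After discarding finitely many terms, $\|f_n1_{A_n}\|_r\ge\theta/2$ for all $n$. For finitely supported $(a_n)$, convexity gives $\Ave_\pm|\sum\pm a_nf_n|^r\ge\max_n|a_nf_n|^r$ pointwise. Since the $A_n$ are disjoint,
\[
\Big(\frac\theta2\Big)^r\sum_n|a_n|^r\le\Ave_\pm\Big\|\sum_n\pm a_nf_n\Big\|_r^r\le\sum_n|a_n|^r.
\]
By unconditionality and \eqref{theta}, $(f_n)$ is equivalent to the unit vector basis of $\ell_r$ with a constant that depends only on $C$ and $\lambda$. This is Johnson's condition.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} F. Albiac and N. J. Kalton, \emph{Topics in Banach space theory}, Graduate Texts in Mathematics 233, Springer, 2006.

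\bibitem{BJLPS} S. Bates, W. B. Johnson, J. Lindenstrauss, D. Preiss and G. Schechtman, \emph{Affine approximation of Lipschitz functions and nonlinear quotients}, Geom. Funct. Anal. 9 (1999), 1092--1127.

\bibitem{BG} F. P. Baudier and C. Gartland, \emph{Umbel convexity and the geometry of trees}, arXiv:2103.16011.

\bibitem{BaLa} F. P. Baudier and G. Lancien, \emph{Asymptotic and nonlinear geometries of Banach spaces and their interactions}, arXiv:2512.00817.

\bibitem{BZ} F. P. Baudier and S. Zhang, \emph{$(\beta)$-distortion of some infinite graphs}, J. London Math. Soc. 93 (2016), 481--501.

\bibitem{BL} Y. Benyamini and J. Lindenstrauss, \emph{Geometric nonlinear functional analysis, Vol. 1}, Amer. Math. Soc. Colloq. Publ. 48, 2000.

\bibitem{DL} A. Dalet and G. Lancien, \emph{Some properties of coarse Lipschitz maps between Banach spaces}, North-West. Eur. J. Math. 3 (2017), 41--62.

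\bibitem{DKLR} S. J. Dilworth, D. Kutzarova, G. Lancien and N. L. Randrianarivony, \emph{Asymptotic geometry of Banach spaces and uniform quotient maps}, Proc. Amer. Math. Soc. 142 (2014), 2747--2762.

\bibitem{GKL1} G. Godefroy, N. J. Kalton and G. Lancien, \emph{Subspaces of $c_0(\NN)$ and Lipschitz isomorphisms}, Geom. Funct. Anal. 10 (2000), 798--820.

\bibitem{GKL2} G. Godefroy, N. J. Kalton and G. Lancien, \emph{Szlenk indices and uniform homeomorphisms}, Trans. Amer. Math. Soc. 353 (2001), 3895--3918.

\bibitem{HOS} R. Haydon, E. Odell and Th. Schlumprecht, \emph{Small subspaces of $L_p$}, Ann. of Math. 173 (2011), 169--209.

\bibitem{J} W. B. Johnson, \emph{On quotients of $L_p$ which are quotients of $\ell_p$}, Compositio Math. 34 (1977), 69--89.

\bibitem{JLPS1} W. B. Johnson, J. Lindenstrauss, D. Preiss and G. Schechtman, \emph{Almost Fr\'echet differentiability of Lipschitz mappings between infinite-dimensional Banach spaces}, Proc. London Math. Soc. 84 (2002), 711--746.

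\bibitem{JLPS2} W. B. Johnson, J. Lindenstrauss, D. Preiss and G. Schechtman, \emph{Lipschitz quotients from metric trees and from Banach spaces containing $\ell_1$}, J. Funct. Anal. 194 (2002), 332--346.

\bibitem{Ki} W. A. Kirk, \emph{Hyperconvexity of $\RR$-trees}, Fund. Math. 156 (1998), 67--72.

\bibitem{KOS} H. Knaust, E. Odell and Th. Schlumprecht, \emph{On asymptotic structure, the Szlenk index and UKK properties in Banach spaces}, Positivity 3 (1999), 173--199.

\bibitem{LR} V. Lima and N. L. Randrianarivony, \emph{Property $(\beta)$ and uniform quotient maps}, Israel J. Math. 192 (2012), 311--323; arXiv:1010.0184.

\bibitem{P} D. Preiss, \emph{Differentiability of Lipschitz functions on Banach spaces}, J. Funct. Anal. 91 (1990), 312--345.

\bibitem{R} M. Ribe, \emph{Existence of separable uniformly homeomorphic nonisomorphic Banach spaces}, Israel J. Math. 48 (1984), 139--147.

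\bibitem{T} B. S. Tsirelson, \emph{Not every Banach space contains an imbedding of $\ell_p$ or $c_0$}, Funct. Anal. Appl. 8 (1974), 138--141.

\bibitem{Z1} S. Zhang, \emph{Coarse quotient mappings between metric spaces}, Israel J. Math. 207 (2015), 961--979.

\bibitem{Z2} S. Zhang, \emph{Asymptotic properties of Banach spaces and coarse quotient maps}, Proc. Amer. Math. Soc. 146 (2018), 4723--4734.

\end{thebibliography}

\end{document}
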